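\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\vr}{\varrho}
\newcommand{\cB}{\mathcal B}
\newcommand{\cN}{\mathcal N}
\newcommand{\cV}{\mathcal V}
\newcommand{\cC}{\mathcal C}
\newcommand{\app}{\mathrm{app}}
\newcommand{\dif}{\mathrm d}
\newcommand{\wick}[1]{\,{:}#1{:}\,}

\begin{document}

\title{A kinetic theorem for the FPU $\alpha+\beta$ chain\\
in the thermodynamic limit}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Take an FPU chain with potential $r^2/2+\alpha r^3/3+\beta r^4/4$ and
excite, at small specific energy $\eps$, a random packet of normal
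modes with wave numbers bounded away from zero. When the modes carry
their second order bound waves, we prove that up to times
$\eps^{-3/2+\delta}$ the packet persists mode by mode, while its
spectrum drifts linearly in time. The drift is
$\eps^2(\beta-\frac23\alpha^2)^2$ times the collision term of the
phonon Boltzmann equation, so it is proportional to the squared
distance from the Toda chain. For exactly Gaussian data we prove
persistence up to times $\eps^{-11/8+\delta}$. The number of particles
may be sent to infinity at fixed $\eps$.
\end{abstract}

\section{Introduction}

The experiment of Fermi, Pasta and Ulam \cite{FPU} puts the energy of
an anharmonic chain into a few normal modes and follows its spreading
to the others. For statistical mechanics two questions matter. Does
such a packet survive for a long time when the number $N$ of particles
goes to infinity at fixed specific energy $\eps$? And by what law does
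it lose its energy? Here we answer both, for random packets in the
chain with cubic and quartic nonlinearity, on the time interval
$t\le\eps^{-3/2+\delta}$. To our knowledge this is the first proof of
the kinetic law for the FPU chain with its cubic term, and the first
in the thermodynamic limit.

The classical results on metastability, such as \cite{BP}, require
$\eps\to0$ as $N\to\infty$; see the survey \cite{BCM}. At fixed $\eps$,
Maiocchi, Bambusi and Carati \cite{MBC} proved that the energies of
packets of modes are adiabatic invariants for times of order
$\eps^{-1}$, and Grava, Maspero, Mazzuca and Ponno \cite{GMMP} did the
same for the Toda integrals. Both works concern the Gibbs measure and
rely on its invariance. Kinetic theory predicts that a spectrum out of
equilibrium evolves on the time scale $\eps^{-2}$ \cite{LS,GLM}, and
simulations show that the relevant parameter is the distance from the
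Toda chain \cite{BCP,FZZ}. The closest rigorous results are those of
Wu \cite{Wu} and of Vassilev and Wu \cite{VW}, who treat the chain
\emph{without} cubic term. They justify the first order kinetic
correction in the regime $\eps=N^{-\gamma}$, $0<\gamma<1$, up to times
almost $\min(N,\eps^{-4/3})$. They use the diagrammatic method of
\cite{DH}, for which an obstruction at $\eps^{-4/3}$ in one dimension
was pointed out in \cite{DIP}.

We follow \cite{MBC} in studying the evolution of observables through
their static norms, but we expand to arbitrarily high order. We do not
estimate diagrams. Instead we bound the first term of the Dyson series
as an operator on Wick polynomials, and obtain all the others by
subdividing the time interval. This last step is borrowed from the
work of Black, Drogin and Hern\'andez \cite{BDH} on random
Schr\"odinger operators. There are two obstacles.

The first comes from the cubic term. A long wave is almost resonant
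with every other wave, so the transformation which removes this term
is singular at small wave numbers. The initial packet contains no free
long waves, but the dynamics creates them. We therefore use a
transformation of Miura type only above a small wave number $m$, and
keep the longer waves as resonant variables, with a weight that
reflects their small amplitude. The terms which would still be too
large then cancel. One of the cancellations is the operator form of
the cancellation of irregular chains in \cite{DH}.

The second obstacle is that the initial measure is not invariant. The
generator then contains terms whose norm grows like the square root of
the volume. We compensate for them by a weight on the degree of the
polynomials, and this is what produces the exponent $3/2$. Nor is
there an a priori bound on the remainder of the expansion. We obtain
one from the Hamiltonian structure of the linearized equations.

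We do not reach the kinetic time $\eps^{-2}$. Moreover, for
$\alpha\ne0$ we prove the kinetic law only for data which include the
bound waves, a correction of relative size $\sqrt\eps$. Without them
we prove persistence only.

Section \ref{s:results} contains the statements. Section \ref{s:main}
proves the kinetic law: its first subsection deduces it from Lemma
\ref{l:main}, and the second proves that lemma. Section \ref{s:pers}
proves persistence. The appendices contain a counting lemma and the
comparison of the expansion with the true solution.

\section{Kinetic estimate for the FPU model}\label{s:results}

We write the periodic chain in the variables $r_x=q_{x+1}-q_x$ and
$p_x$, $x\in\Z/N\Z$:
\begin{equation}
\dot r_x=p_{x+1}-p_x,\quad \dot p_x=V'(r_x)-V'(r_{x-1}),\quad
V(r)=\frac{r^2}2+\frac{\alpha r^3}3+\frac{\beta r^4}4 .
\end{equation}
Here $\alpha\in\R$ and $\beta>0$ are fixed. The total length
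$\sum r_x$ is conserved and is not prescribed. The Toda potential with
the same cubic term has quartic coefficient $\frac23\alpha^2$, and we
set
\[
\gamma=\beta-\tfrac23\alpha^2 .
\]

The shape of the packet is a real, even, smooth function $f$ on
$\R/2\pi\Z$ which vanishes near $0$ and $\pi$. Put
\[
e=f^2,\qquad \bar e=\frac1{2\pi}\int e,\qquad g=\sqrt\eps,\qquad
c^2=1+\eps(3\beta-2\alpha^2)\bar e .
\]
The number $c$ is the renormalized speed of sound. We collect the
variables in one field on a ring of $n=2N$ sites,
\[
r_x=g\psi_{2x},\qquad p_x=cg\psi_{2x-1},\qquad
\hat\psi_a=\frac1{\sqrt n}\sum_ye^{-iay}\psi_y,\quad
a\in\tfrac{2\pi}n\Z/2\pi\Z .
\]
Let $(D\psi)_y=\psi_{y+1}-\psi_{y-1}$, with symbol $2i\sin a$. The
harmonic chain with sound speed $c$ is $\dot\psi=cD\psi$. For
$0<a<\pi$, $\hat\psi_a$ is the amplitude of its travelling wave with
wave number $2a$, and $E_a=|\hat\psi_a|^2$ is the energy of this wave
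in units of $c^2\eps$. The long waves are those with $a$ near $0$ or
$\pi$. For a real, even, smooth $\nu$, the energy per particle of the
corresponding packet is
\[
\Phi_\nu=\frac1n\sum_a\nu(a)E_a .
\]

Let $\xi_y$ be independent standard Gaussian variables, and define
$z^0$, $\phi^0$ by $\hat z^0_a=f(a)\hat\xi_a$ and
$\hat\phi^0_a=\hat z^0_a/(2i\sin a)$. Let $B$ be the symmetric
bilinear map with
\begin{equation}\label{B}
B(\phi,\phi)_y=\begin{cases}
-2\phi_y^2-\phi_{y+1}^2-\phi_{y-1}^2,&y\text{ even},\\
-2\phi_y(\phi_{y+1}+\phi_{y-1}),&y\text{ odd}.\end{cases}
\end{equation}
We consider two initial conditions:
\begin{align}
\psi(0)&=z^0,\tag{G}\\
\psi(0)&=z^0+g\alpha c^{-2}\big(B(\phi^0,\phi^0)-\E B(\phi^0,\phi^0)\big).
\tag{B}
\end{align}
The first is the Gaussian packet with spectrum $e$. The second adds to
it the bound waves which the cubic term forces at second order. They
coincide if $\alpha=0$.

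Finally, with $a_0=\pi-a_1-a_2-a_3$ and
$\Omega=2\sum_{i=0}^3\sin a_i$, define
\begin{equation}\label{coll}
\cC(\nu)=3\pi\int\delta(\Omega)\Big(\sum_{i}\nu(a_i)\sin a_i\Big)
\Big(\sum_{i}\sin a_i\prod_{j\ne i}e(a_j)\Big)
\frac{\dif a_1\dif a_2\dif a_3}{(2\pi)^3}.
\end{equation}
This is the collision term of the phonon Boltzmann equation of the
quartic chain \cite{LS,GLM}, evaluated at $e$ and tested against
$\nu$. It is well defined because $0$ is a regular value of $\Omega$.
Indeed, at a critical point all the $\cos a_i$ are equal, so
$a_i=\pm a_0$, and $\Omega=0$ would then force $\sum a_i=0$ instead of
$\pi$.

\begin{theorem}\label{t:kin}
For every $\delta>0$ there are $\kappa,\eps_0,C>0$ such that, for
$\eps<\eps_0$, $N\ge\eps^{-4}$ and $0\le t\le\eps^{-3/2+\delta}$, the
solution with datum \textup{(B)} satisfies
\begin{equation}
\E\,\Big|\Phi_\nu(t)-\frac1{2\pi}\int\nu e-\eps^2t\,\gamma^2\,\cC(\nu)\Big|
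\le C\big(\eps+\eps^{2+\kappa}t\big).
\end{equation}
\end{theorem}

\begin{remark}
The constants may depend on $\alpha,\beta,f,\nu$, but not on $N$. The
estimate concerns typical trajectories and not only the mean spectrum.
When $\gamma^2\cC(\nu)\ne0$, the drift exceeds the error as soon as
$t\gg\eps^{-1}$, that is, just beyond the time scale of
\cite{MBC,GMMP}.
\end{remark}

On the same time interval even the phases of the modes stay under
control.

\begin{theorem}\label{t:pers}
For every $\delta>0$ there are $\kappa,\eps_0>0$ such that, for
$\eps<\eps_0$, $N\ge\eps^{-4}$ and all $y$,
\[
\E\big|\psi_y(t)-(e^{ctD}z^0)_y\big|^2\le\eps^{\kappa}.
\]
This holds for $0\le t\le\eps^{-3/2+\delta}$ with datum \textup{(B)},
and for $0\le t\le\eps^{-11/8+\delta}$ with datum \textup{(G)}.
\end{theorem}

We record two consequences. The first is that the single mode energies
are frozen.

\begin{corollary}
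Under the hypotheses of Theorem \ref{t:pers},
\[
\frac1{2N}\sum_a\E|E_a(t)-E_a(0)|\le C\eps^{\kappa/2}.
\]
\end{corollary}
\begin{proof}
The flow $e^{ctD}$ preserves every $E_a$. Apply Plancherel's identity
and the Schwarz inequality at times $0$ and $t$.
\end{proof}

The second is that, away from the Toda case, the packet really leaks.

\begin{corollary}
Let $0<a_*<\pi/4$ and $e>0$ on $(a_*,3a_*)$. Let $\nu\ge0$ satisfy
$\nu e=0$, and $\nu(a)>0$ when $|\sin a|<\sin a_*$. Then
$\cC(\nu)>0$, and under the hypotheses of Theorem \ref{t:kin}
\[
\frac{\Phi_\nu(t)}{\eps^2t}\to\gamma^2\cC(\nu)\quad\text{in }L^1,
\qquad\text{as }\eps\to0,\ \eps t\to\infty,
\]
uniformly in $N$.
\end{corollary}
\begin{proof}
By symmetry and $\nu e=0$, the product of the two sums in \eqref{coll}
can be replaced by $4\nu(a_0)\sin^2a_0\,e(a_1)e(a_2)e(a_3)\ge0$. Take
$a_1=a_2=a$ and $a_3=-b$. Then $\Omega/2=2\sin a-\sin b+\sin(2a-b)$.
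For $a=a_*$ this is positive at $b=2a_*$ and negative at $b=3a_*$.
Hence, for $a$ slightly larger than $a_*$, it vanishes at some
$b\in(2a,3a_*)$. There $0<|\sin a_0|<\sin a_*$, so the integrand is
positive.
\end{proof}

\section{Proof of Theorem \ref{t:kin}}\label{s:main}

\subsection{The proof}

We use $ct$ as the time variable and write $\alpha,\beta$ for
$\alpha/c^2,\beta/c^2$. These changes are of relative size $\eps$ and
do not affect Theorem \ref{t:kin}. If $\chi$ is the indicator function
of the even sites, the equations become
\begin{equation}\label{eq}
\dot\psi=X(\psi):=D\psi+D\chi\big(g\alpha\psi^2+g^2\beta\psi^3-g^2\sigma\psi\big),
\end{equation}
with $\sigma=(3\beta-2\alpha^2)\bar e+O(g^2)$.

Fix $\delta_0>0$, and let $T$ and $\vr$ satisfy
\begin{equation}\label{par}
g^{-2}\le T\le\vr^{12},\qquad \eta:=g^2\vr^8\le g^{\delta_0}.
\qquad\text{Set}\quad m:=g\vr=\eta^{1/2}\vr^{-3}.
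\end{equation}
The whole construction is made on a \emph{small ring}. From now on $n$
is its length, the least even integer above $K_0T$, where $K_0$ is a
large constant. Thus $n$ and $\vr$ lie between fixed positive powers
of $1/g$, and $m\ge1/n$. We write $F\lesssim F'$ for
$|F|\le C(\log n)^CF'$, where $C$ may depend on the degrees and orders
involved.

Let $s(a)=|\sin a|$ and $w=\max(s,m)$. Fix a small $c_0>0$ with
$s\ge4c_0$ on the support of $e$. A mode is \emph{hard} if
$s\ge c_0$ and \emph{soft} if $s\le m$. Let $P$ be the projection on
the soft modes, $Q=1-P$ and $\theta=D^{-1}Q$. Both projections commute
with $\chi$. For a field $z$ we write
\[
u=Pz,\qquad v=Qz,\qquad\phi=\theta z .
\]

\paragraph{The normal form.}
From \eqref{B} one checks, separately on even and odd sites, that
\begin{equation}\label{hom}
2B(\phi,D\phi)-DB(\phi,\phi)=D\chi(D\phi)^2 .
\end{equation}
Put
\[
b(z)=B(\phi,\phi)-\E B(\phi^0,\phi^0),\qquad \psi=z+g\alpha b(z),
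\qquad \cB\zeta=2g\alpha B(\phi,\theta\zeta).
\]
Datum (B) corresponds to $z=z^0$. The mean subtracted in $b$ has
period $2$ and is annihilated by $D$. So \eqref{hom} gives, for any
curve $z(t)$,
\begin{equation}\label{nf}
\dot\psi-X(\psi)=(1+\cB)(\dot z-Dz)-D\cN,
\end{equation}
where
$\cN=\chi\big(g\alpha(\psi^2-v^2)+g^2\beta\psi^3-g^2\sigma\psi\big)
=\sum_{k=1}^5g^k\cN_k$. With $\bar e_n=n^{-1}\sum_ae(a)$,
\[
\cN_1=\alpha\chi(2vu+u^2),\qquad
\cN_2=\chi\big(2\alpha^2zb+\beta z^3-(3\beta-2\alpha^2)\bar e_nz\big).
\]
The $O(g^2)$ remainder of $\sigma$ is put into $\cN_4$. Each $\cN_k$
is a local polynomial in $(z,\phi)$ with bounded coefficients, whose
monomials have degrees $k+1,k-1,\dots$ For a large integer $I$ we
study the equation
\begin{equation}\label{Y}
\dot z=Dz+Y(z),\qquad Y=\sum_{0\le i<I}(-\cB)^iD\cN .
\end{equation}
The reflection $y\mapsto-y$ commutes with $\chi,B,P$ and anticommutes
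with $D,\theta$. Hence every term of $Y$ is odd under it.

\paragraph{Wick polynomials.}
Wick products are taken with respect to the law of $z^0$, for which
$\E\hat z^0_a\hat z^0_{a'}=e(a)\delta_{a+a'}$. Polynomials are
regarded as functions on all of $\R^n$. For
$F=\sum_p\sum F_p(a_1,\dots,a_p)\wick{\hat z_{a_1}\cdots\hat z_{a_p}}$
with symmetric $F_p$, set
\[
\|F\|_\vr=\sum_p\vr^p\|F_p\,w^{\otimes p}\|_{\ell^2}.
\]
Since $e\le Cw^2$, and all $L^q$ norms of Gaussian polynomials of
bounded degree are equivalent \cite[Ch.~5]{J}, we have
\begin{equation}\label{hyp}
|\E F(z^0)|\le\|F\|_\vr,\qquad
\|F(z^0)-\E F(z^0)\|_{L^q}\le C_q\vr^{-1}\|F\|_\vr\qquad(q<\infty).
\end{equation}
The free generator $L_0=Dz\cdot\nabla$ commutes with Wick ordering,
and $e^{tL_0}$ is an isometry for this norm.

Write $z=v+u$ in $\cN_k$ and Wick order $Y$. This gives a finite sum
of \emph{vertices}
\begin{equation}\label{vertex}
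\hat Y_a=n^{-(d-1)/2}\sum_{a_1+\dots+a_d\equiv a\ (\mathrm{mod}\ \pi)}
K(a;a_1,\dots,a_d)\wick{\hat z_{a_1}\cdots\hat z_{a_d}} .
\end{equation}
We call $a$ the output and $a_1,\dots,a_d$ the inputs. A vertex is
labelled by $(i,k,j)$, where $i$ is the power of $\cB$, $k$ is the
index of $\cN_k$ and $j$ is the number of factors $u$, and by its
degree $d=i+k+1-2l$, $l\ge0$. Always $k+j\ge2$. A factor $u$ is never
contracted, because $e$ vanishes on soft modes.

Let $K^w=Kw(a_1)\cdots w(a_d)/w(a)$. In $K^w$ each factor $v$ or
$\phi$ contributes $O(1)$ and each $u$ contributes $m$. For $i=0$ the
output contributes $s/w\le1$. For $i\ge1$ the term has the form
\begin{equation}\label{nest}
(-2g\alpha)^iB\big(\phi,\theta B(\phi,\dots\theta B(\phi,g^kQ\cN_k)\dots)\big),
\end{equation}
with $i-1$ explicit factors $\theta$. Each of them, and the output,
contributes at most $1/m$. Therefore
\begin{equation}\label{sym}
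K^w\lesssim g^{i+k}m^{j-i}\le g^2\vr^{3-d-G},\qquad G=2l+3(k+j-2).
\end{equation}
If $i\ge1$ and the output is hard, there is a further factor $m$.

The lowest vertices can be computed. Those with $d=0$ vanish, since a
field of period $2$ is even under reflection. Next,
$\E z^0_y\phi^0_y=0$ and $\E z^0_y\phi^0_{y\pm1}=\pm\bar e_n/2$. By
\eqref{B}, the linear part of $\cN_2$ is thus
\[
\chi\big(-2\alpha^2v+3\beta z-(3\beta-2\alpha^2)z\big)\bar e_n
=2\alpha^2\bar e_n\chi u .
\]
The linear part of $B(\phi,Q\chi vu)$ is $\frac12\bar e_nD\chi u$;
here $Q$ acts as the identity because the contracted mode is hard. So
the linear parts of $g^2D\cN_2$ and $-g\cB D\cN_1$ cancel. We discard
them, and then \emph{every vertex with $d=1$ has $l\ge2$}.

Finally, on even sites $B(\phi,\phi)$ has symbol
$(1+\cos(a_1+a_2))/(2\sin a_1\sin a_2)$ as a form in $v$. Hence the
vertex $(0,2,0)$ with $d=3$, which we call \emph{principal}, is
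\[
\hat Y^*_a=\frac{ig^2\sin a}n\sum\Gamma(a_1,a_2,a_3)
\wick{\hat v_{a_1}\hat v_{a_2}\hat v_{a_3}},
\]
where
\begin{equation}\label{Gamma}
\begin{split}
\Gamma&=\beta+\frac{\alpha^2}3\sum_{i<j}\frac{1+\cos(a_i+a_j)}{\sin a_i\sin a_j}\\
&=\gamma+\frac{\alpha^2}3\,
\frac{\sin a_1+\sin a_2+\sin a_3+\sin(a_1+a_2+a_3)}{\sin a_1\sin a_2\sin a_3}.
\end{split}
\end{equation}
Note that $\Gamma(a,a',-a')$ does not depend on $a$.

\paragraph{The expansion.}
Let $\cV=Y\cdot\nabla$. By the product formula for Wick monomials, a
vertex acts on a Wick polynomial as follows. It removes a factor
$\hat z_a$, contracts $p-1$ of its inputs with other factors, and
inserts the remaining $p'=d+1-p$ inputs. We call the resulting
operator $W$ a \emph{piece of type $(p,p')$}, and a \emph{sink} if
$p'=0$. Thus $\cV$ is a finite sum of pieces. Write
$W(t)=e^{-tL_0}We^{tL_0}$.

\begin{lemma}\label{l:main}
On polynomials of bounded degree with the norm $\|\cdot\|_\vr$, every
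piece satisfies
\[
\Big\|\int_t^{t+h}W(t')\,\dif t'\Big\|\lesssim\eta_W\,(h/T)^{1/2},
\qquad 0\le h\le T,
\]
with $\eta_W=\eta$. For a sink which does not come from the principal
vertex one can take $\eta_W=\eta(\eta^{1/2}+\vr^{-1})$.
\end{lemma}

This is proved in Subsection \ref{s:lemma}. As in \cite{BDH}, it
controls all the iterated integrals.

\begin{lemma}\label{l:words}
For pieces $W_1,\dots,W_r$ and $0\le h\le T$,
\[
\Big\|\int_{t<t_1<\dots<t_r<t+h}W_r(t_r)\cdots W_1(t_1)\Big\|
\lesssim\eta_{W_1}\cdots\eta_{W_r}(h/T)^{r/2}.
\]
\end{lemma}
\begin{proof}
We use induction on $r$. Let $r\ge2$, let $\mu(h)$ be the supremum over
$t$ of the left side, and let $\mu_0(h)$ be the right side. Split the
interval in two halves. The part of the integral in which both halves
contain some $t_i$ is a sum of products of two shorter integrals. So
$\mu(h)-2\mu(h/2)\le C(\log n)^C\mu_0(h)$. Also
$2\mu_0(h/2)\le\mu_0(h)$. Iterate $C'\log n$ times, and finish with
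the trivial bound $\mu(h')\le(n^Ch')^r$.
\end{proof}

Let $\mathcal I_r(t)$ be the integral of $\cV(t_r)\cdots\cV(t_1)$ over
$0<t_1<\dots<t_r<t$. If $z(t)$ solves $\dot z=Dz+\lambda Y(z)$, then
$e^{tL_0}\mathcal I_r(t)F$ is the coefficient of $\lambda^r$ in
$F(z(t))$. Let $z^{(r)}(t)$ be the coefficient of $\lambda^r$ in $z(t)$
itself, with $z(0)=z^0$. For $t\le T$ we have
\begin{equation}\label{mom}
\|z^{(r)}_y(t)\|_{L^q}+\|(\theta z^{(r)})_y(t)\|_{L^q}\lesssim\eta^r .
\end{equation}
Indeed, $z_y$ and $\phi_y$ have norm at most $\vr$, so \eqref{hyp} and
Lemma \ref{l:words} bound the fluctuations. The means come only from
the modes $a=0,\pi$ of these observables, which have norm at most
$2n^{-1/2}\vr\le1$. For a large integer $M$ we set
\[
z^\app=\sum_{r\le M}z^{(r)},\qquad\psi^\app=z^\app+g\alpha b(z^\app).
\]
We identify the small ring with the sites $-n/2<y\le n/2$ of the true
chain, and use the same variables $\xi_y$ on both.

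\begin{lemma}\label{l:app}
Let $A>0$. If $I$ is large, $M$ is large in terms of $I$, and $\eps$
is small, then
\[
\E|\psi_y(t)-\psi^\app_y(t)|^2\le n^{-A}\qquad
\text{for }2N\ge n,\ |y|\le n/10,\ 0\le t\le T .
\]
\end{lemma}

We also need to count the modes in an energy shell. Let $|q|$ denote
the distance of $q$ from $2\pi\Z$.

\begin{lemma}\label{l:count}
Let $1\le h\le n$ and $E\in\R$. Among the $p$-tuples of modes with
$b_1+\dots+b_p=q$, let $\rho_p$ be the fraction for which
$|2\sum\sin b_i-E|\le1/h$.
\begin{itemize}
\item[(i)] $\rho_2\lesssim(h|q|)^{-1/2}$. If $E=\pm2\sin q$, then
$\rho_2\lesssim h^{-1}s(q)^{-2}$. If $|q-\pi|\le1$ and $|E|\le1$, then
$\rho_2\lesssim h^{-1}$.
\item[(ii)] $\rho_3\lesssim h^{-2/3}$. The triples with
$\max_is(b_i)\ge\tau$ contribute $\lesssim(h\tau)^{-1}$.
\item[(iii)] $\rho_p\lesssim h^{-1}$ for $p\ge4$.
\end{itemize}
\end{lemma}

These two lemmas are proved in Appendices \ref{a:app} and
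\ref{a:count} respectively.

\begin{proof}[Proof of Theorem \ref{t:kin}]
Take $T=\max(t,g^{-2})$ and $\vr=T^{1/12}$. Then \eqref{par} holds,
and
\begin{equation}\label{scale}
T^{-1/2}\vr^2\eta^2=g^4T .
\end{equation}

\emph{Reduction to the small ring.} On the true chain, $\Phi_\nu$ is
the average over $y$ of $\sum_{y'}\check\nu_{y'}\psi_y\psi_{y+y'}$,
where $\check\nu$ decays faster than any power. By Lemma \ref{l:app}
and its translates, each term can be replaced, with a negligible error
in $L^1$, by a variable of bounded variance which depends on $n$
consecutive $\xi$'s. Hence $\Phi_\nu(t)$ differs in $L^1$ from
$\E\Phi_\nu(\psi^\app(t))$, computed on the small ring, by
$O((n/N)^{1/2}+n^{-1})=O(\eps)$.

Write $\Phi_\nu(z+g\alpha b(z))=\Phi_\nu(z)+gF_3+g^2F_4$. By
\eqref{mom}, for each of these three polynomials
\[
\E F(z^\app(t))=\sum_{r\le M}\E\,\mathcal I_r(t)F+O(n^C\eta^M).
\]
Their nonconstant parts have norms $O(n^{-1/2}\vr^2)$,
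$O(n^{-1/2}\vr^3)$ and $O(n^{-1/2}\vr^4)$ respectively. Moreover
$\E F_3=0$ and $\E F_4=O(1)$. So $g^2F_4$ contributes $O(g^2)$, and
$gF_3$ contributes
\[
\lesssim gT^{-1/2}\vr^3\eta=g^3T^{5/12}\le g^{4+1/6}T .
\]
It remains to expand $\Phi_\nu(z)$, which is invariant under
$e^{tL_0}$.

\emph{Error terms.} The term $r=0$ is $\frac1{2\pi}\int\nu e+O(n^{-1})$.
The term $r=1$ is $t\,\E\cV\Phi_\nu$, which vanishes by reflection.
The terms $r\ge3$ are $\lesssim g^4T\eta$ by \eqref{scale}.

For $r=2$ the second piece $W_2$ must be a sink. If it is not
principal, the contribution is $\lesssim g^4T(\eta^{1/2}+\vr^{-1})$.
Suppose it is principal. Then $W_1$ has type $(1,3)$ or $(2,4)$, and
the contribution is
\[
\lesssim g^2\sup|K^w_{W_1}|\;n^{-3}\sum T\min(T,|\Omega|^{-1})
\lesssim g^2T\sup|K^w_{W_1}| .
\]
The sum is over the quartets with $\sum a_i\equiv0$ mod $\pi$, and we
used Lemma \ref{l:count}(iii). By \eqref{sym} this is
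$\lesssim g^4T/\vr$ unless $d=3$ and $G=0$, that is, unless $W_1$ comes
from the principal vertex or from $(1,1,1)$. In the latter case $W_1$
inserts a soft mode, which must be the output of $W_2$. The factor of
$\Phi_\nu$ left untouched by $W_1$ is then contracted, so the output
of $W_1$ is hard. This gains a factor $m$.

\emph{The main term.} Let both pieces be principal. Write
$S_i=\sin a_i$, and let $\Gamma_i$ be $\Gamma$ evaluated at the three
modes other than $a_i$. Put
\[
\mathcal A=\sum_i\nu(a_i)S_i\Gamma_i,\qquad
\mathcal S=\sum_iS_i\Gamma_i\prod_{j\ne i}e(a_j).
\]
Apart from the cutoffs $Q$, the first piece produces the quartic
kernel $-ig^2\mathcal A/(2n^2)$. The sink sends
$\wick{\hat z_{a_0}\cdots\hat z_{a_3}}$ to $6ig^2\mathcal S/n$. The
product $\mathcal A\mathcal S$ is smooth, because in the $i$-th term
of $\mathcal S$ only $S_i$ can vanish, and the factor $S_i$ cancels
the corresponding pole of $\mathcal A$.

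The cutoffs matter only when one mode is soft and three lie in the
support of $e$. Then $|\Omega|\ge1/C$, because
\[
\sin a+\sin a'\mp\sin(a+a')\ne0\qquad
\text{whenever }a,\,a',\,a+a'\notin\pi\Z .
\]
So removing the cutoffs costs $O(g^4)$. Since $\mathcal A\mathcal S$ is
even, we are left with
\begin{equation}\label{main}
\frac{3g^4}{n^3}\sum_{\sum a_i\in\{0,\pi\}}\mathcal A\mathcal S\,
\frac{1-\cos t\Omega}{\Omega^2},\qquad
\frac{1-\cos t\Omega}{\Omega^2}=\int_0^t(t-t')\cos t'\Omega\,\dif t' .
\end{equation}
As $t'\le n/K_0$, Poisson summation and integration by parts replace
the sum by an integral, with an error smaller than any power of $1/n$.

If $\sum a_i=0$, then
$\Omega=8\sin\frac{a_1+a_2}2\sin\frac{a_1+a_3}2\sin\frac{a_2+a_3}2$.
On each of the three transversal planes where $\Omega=0$, the quartet
has the form $(a,-a,a',-a')$. There $\mathcal S=0$, because
$\Gamma(a,a',-a')$ does not depend on $a$. So
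$|\mathcal A\mathcal S|\le C|\Omega|$, and this part of \eqref{main} is
$\lesssim g^4$.

If $\sum a_i=\pi$, then $0$ is a regular value of $\Omega$. This part
of \eqref{main} is therefore
\[
3\pi g^4t\int\delta(\Omega)\mathcal A\mathcal S\,
\frac{\dif a_1\dif a_2\dif a_3}{(2\pi)^3}+O(g^4).
\]
Here the last numerator in \eqref{Gamma} equals $\Omega/2$. Thus all
the $\Gamma_i$ equal $\gamma$ on the resonant surface, and we obtain
$g^4t\gamma^2\cC(\nu)$. All the errors are $O(g^2+g^{4+2\kappa}T)$ for
some $\kappa>0$, which proves the theorem.
\end{proof}

\subsection{Proof of Lemma \ref{l:main}}\label{s:lemma}

Let $b_1,\dots,b_p$ be the modes removed by $W$, with $b_1$ the output,
and let $c_1,\dots,c_{p'}$ be the inserted modes. Put
\[
q=\sum b_i,\qquad q'=\sum c_i\in\{q,q+\pi\},\qquad
\Omega=2\sum\sin c_i-2\sum\sin b_i .
\]
Fix $q$, $q'$ and the modes not involved. Up to the weight
$\vr^{p'-p}$ and a combinatorial constant, $W$ is then an integral
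operator between normalized counting measures, with kernel
$K^w\prod_{i\ge2}e(b_i)/w(b_i)^2$. For a sink there is an additional
factor $\sqrt n$. We may symmetrize the kernel in the $b_i$.

Integration in time multiplies the kernel by a factor of modulus at
most $\min(h,2/|\Omega|)$. All our estimates will use only the modulus
of the resulting kernel. As $\Omega$ is bounded, the case $h<1$
follows from $h=1$, and we assume $h\ge1$. Cut both sides into energy
shells of width $1/h$ and use Schur's test. This bounds the norm by
\begin{equation}\label{schur}
\lesssim\sup|K^w|\;h\sqrt{\rho_p\rho_{p'}}\;\vr^{p'-p},
\qquad\rho_1:=1,\quad\rho_0:=n,
\end{equation}
where each $\rho$ is maximized over $E$.

Suppose that the norm is $\lesssim g^2\vr^{3-d-G}\vr^{p'-p}h^\vartheta$
with $\frac12\le\vartheta\le1$, times $\sqrt n$ for a sink. By
\eqref{par}, its ratio to $\eta(h/T)^{1/2}$ is then
$\lesssim\vr^{12\vartheta-4-2p-G}$, times $\vr^6$ for a sink. So it is
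enough to verify
\begin{equation}\label{crit}
12\vartheta\le4+2p+G\quad\text{if }p'\ge1,\qquad
12\vartheta\le2p-2+G\quad\text{if }p'=0 .
\end{equation}
The value $\vartheta=1$ is always available. The value of $G$ in
\eqref{sym} can be raised in three ways.
\begin{itemize}
\item[(a)] By $3$ if $i\ge1$ and the output is hard, as already noted.
\item[(b)] By $3$ if $i\ge2$ and $i>d$, or if $(i,k,d)=(2,1,2)$.
\item[(c)] By $3/2$ if $j\ge1$, $p'=2$ and we take $\vartheta=1$.
\end{itemize}

To prove (b), suppose that in the Wick ordering of \eqref{nest} a
factor inside one of the explicit $\theta$'s is contracted with a
factor outside it. The sum over the contracted mode then replaces
$\sup|\theta|\le1/m$ by $n^{-1}\sum_a|\theta(a)|\lesssim1$, which gains
a factor $m$. If there is no such contraction, the $i-1$ outer factors
$\phi$ are inputs. The argument of the innermost $\theta$ must contain
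a further input, since $\theta$ vanishes at $0$ and $\pi$. Hence
$d\ge i$. If $(i,k,d)=(2,1,2)$, that further input is $u$, and the
term vanishes because $\theta$ vanishes on soft modes.

Statement (c) holds because one of the two inserted modes is soft, and
the soft modes form a fraction $O(m)$ of all modes.

\paragraph{Many modes.}
If $p\ge3$ and $p'\ge1$, or if $p=2$ and $p'\ge3$, Lemma \ref{l:count}
gives $\vartheta=2/3$. If $p=1$ and $p'\ge4$, it gives
$\vartheta=1/2$. In both cases \eqref{crit} holds.

\paragraph{Type $(1,3)$.}
Here $\vartheta=2/3$ is available, and it suffices if $G\ge2$.
Otherwise $G=0$ and the vertex is principal or $(1,1,1)$. In both
cases $K^w\lesssim g^2\max_iw(c_i)$. For the principal vertex this
follows from \eqref{Gamma}, and for the other one from the factor $v$
in $\cN_1$. By Lemma \ref{l:count}(ii), the mean square of the kernel
is $\lesssim g^4(h+m^2h^{4/3})\lesssim g^4h$. So $\vartheta=1/2$.

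\paragraph{Type $(2,2)$.}
If $|q|,|q'|\ge c_0$, then \eqref{schur} gives $\vartheta=1/2$.
Suppose that $q'=q+\pi$ and one of $|q|,|q'|$ is less than $c_0$. The
energy of that pair is at most $1$ in modulus, so the last estimate of
Lemma \ref{l:count}(i) applies to the other pair. The
Hilbert--Schmidt norm then gives $\vartheta=1/2$.

There remains $q=q'$ with $|q|<c_0$. The output is hard, because $b_2$
lies in the support of $e$. If $l\ge1$, then $i\ge1$ or $k\ge4$, so
$G\ge5$. If $l=0$ and $j\ge1$, the vertex is $(0,2,j)$ or $(1,1,j)$,
so $G\ge9/2$ by (a) and (c). In these cases $\vartheta=1$ suffices.
For the principal vertex, the symmetrized kernel is bounded by $Cg^2$
times the modulus of
\[
\sin c_1\sin c_2\big[\sin b_1\,\Gamma(-b_2,c_1,c_2)e(b_2)
+\sin b_2\,\Gamma(-b_1,c_1,c_2)e(b_1)\big].
\]
This function is smooth and vanishes for $q=0$, so it is $O(|q|)$. The
norm is $\lesssim g^2|q|\,h\,(h|q|)^{-1/2}\lesssim g^2h^{1/2}$.

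\paragraph{Type $(2,1)$.}
Let $l\ge1$. If $|q|\ge c_0$, then $\vartheta=3/4$ and $G\ge2$. If
$|q|<c_0$, the output is hard and either $i\ge1$ or $k\ge3$, so
$G\ge5$. Either way \eqref{crit} holds.

If $l=0$, the vertex is $2g\alpha D\chi vu$. Its symmetrized kernel is
bounded by $Cgm\,|\sin b_1\,e(b_2)+\sin b_2\,e(b_1)|$. Here $b_1,b_2$
are hard and $q$ is within $O(m)$ of $0$ or $\pi$. Near $\pi$ we have
$|\Omega|\ge1/C$. Near $0$ the kernel is $O(gm|q|)$, while
\[
|\Omega|\ge2|\sin q|-4\big|\sin\tfrac q2\cos\tfrac{b_1-b_2}2\big|\ge|q|/C .
\]
So the kernel is $O(gm|\Omega|)$, and after integration in time it is
$O(gm)=O(g^2\vr)$. This allows $\vartheta=1/2$.

\paragraph{Type $(1,2)$.}
Let $a=b_1$. If $i=0$, then $K^w\lesssim gm\,s(a)$. For $k=1$ this
holds because $w(c_1),w(c_2)\le2w(a)$, and for $k\ge3$ because
$g^3/m\le gm$. The second estimate of Lemma \ref{l:count}(i) shows
that
\begin{equation}\label{three}
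\frac1n\sum_{c_1}s(a)^2\min(h,|\Omega|^{-1})^2\lesssim h,
\end{equation}
so $\vartheta=1/2$.

If $i\ge1$, then $l\ge1$, and $\vartheta=1$ suffices as soon as
$G\ge6$. This is clear for $l\ge3$. For $l=2$ we have $i+k=5$, so
either $k\ge3$ or (b) applies. For $l=1$ and $j\ge1$ we get
$G\ge2+3+3/2$ from (c), using also (b) when $(i,k)=(2,1)$.

Only the vertex $(1,2,0)$ with $d=2$ is left. We claim that it
satisfies
\begin{equation}\label{special}
K^w\lesssim g^3\,\frac{s(a)+|\Omega|}{w(a)},\qquad
\Omega=2(\sin a_1+\sin a_2-\sin a).
\end{equation}
This is obvious for hard $a$, so let $s(a)<c_0$. The linear part of
$\cN_2$ contains no $v$, so the outer $\phi$ in \eqref{nest} is
contracted. The argument of $Q$ is then hard, and $Q$ acts as the
identity. Since $v=D\phi$, the vertex is $g^3$ times a local quadratic
form in $\phi$. For each of the two choices of $a-a_1-a_2$, its symbol
is a trigonometric polynomial $\tilde K(a_1,a_2)$ with bounded degree
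and coefficients. It is symmetric, and it is odd by reflection. Hence
$\tilde K(a_1,-a_1)=0$ and $\tilde K(0,\pi)=\tilde K(\pi,0)=0$. If
$a_1+a_2$ is near $0$, we get $\tilde K=O(s(a))$. If it is near $\pi$,
we get $\tilde K=O(s(a)+s(a_1))$, while $\Omega=4\sin a_1+O(s(a))$.
This proves \eqref{special}. Together with \eqref{three} it gives
$\vartheta=1/2$, because $g^3/m\le g^2\vr$.

\paragraph{Types $(1,1)$ and $(2,0)$.}
Here $d=1$, so $l\ge2$ and $i+k=2l\ge4$. Either $k\ge3$ or (b)
applies. Thus $G\ge7$, which settles type $(1,1)$. For the sink we
have $j=0$ and $k\ge2$, and the output is hard. By \eqref{sym}, (a)
and (b), the kernel contains at least $k-2+\min(i,2)\ge2$ factors $m$,
besides $\vr^{-2l}$. With $\vartheta=1$, the ratio to
$\eta(h/T)^{1/2}$ is $\lesssim\vr^{10-2l}m^2\le\eta$.

\paragraph{The other sinks.}
Sinks have $j=0$. For $p\ge4$ we have $\vartheta=1/2$, and
\eqref{crit} holds. It holds with a margin of at least $2$ unless
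$p=4$ and $G=0$, which is the principal sink.

For $p=3$ two of the modes are hard, so $\vartheta=1/2$ by Lemma
\ref{l:count}(ii). Now \eqref{crit} requires $G\ge2$. We have
$G\ge4$ except for the vertex $(1,2,0)$. For that vertex,
\eqref{special} and $n^{-1}\sum w^{-2}\le C/m$ bound the root mean
square of the integrated kernel by
\[
\lesssim g^3(h^{1/2}+m^{-1/2})\lesssim g^2\vr^{-1}m^{1/2}h^{1/2},
\]
which corresponds to $G=7/2$. So every sink except the principal one
gains a factor $\eta^{1/2}+\vr^{-1}$. \qed

\section{Proof of Theorem \ref{t:pers}}\label{s:pers}

Consider first datum (B), with $T$ and $\vr$ as in the proof of
Theorem \ref{t:kin}. By \eqref{mom},
\[
\|\psi^\app_y(t)-(e^{tD}z^0)_y\|_{L^2}\lesssim\eta+g .
\]
For $t\le T$ the kernel of $e^{tD}f$ is negligible at distances
greater than $n/4$. So the free solutions on the two rings agree at
$y=0,1$ up to any power of $1/n$. Lemma \ref{l:app} and translation
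invariance complete the proof.

For datum (G) we may assume $\delta<1/2$. Choose
\[
T=g^{-11/4+\delta},\qquad\vr=g^{-1/4+\delta/10},\qquad
\vr_1=g^{\delta/100}\vr .
\]
Then \eqref{par} holds. The initial value of $z$ must now solve
$z+g\alpha b(z)=z^0$. We reach it by following the solution of
$z+\tau g\alpha b(z)=z^0$ for $0\le\tau\le1$, that is, the flow of
\[
Y^\tau=-\sum_{0\le i<I}(-\tau\cB)^ig\alpha b ,
\]
where we have again truncated the inverse of $1+\tau\cB$. The $i$-th
term contains $i$ explicit factors $\theta$. Its vertices have
$d\le i+2$, $d\equiv i$ mod $2$, and
\[
K^w\lesssim\frac{g\vr^{-i}}{w(a)}\le\vr^{-i-1}.
\]
We estimate their pieces in the norm $\|\cdot\|_{\vr_1}$, with no
integration in time.
\begin{itemize}
\item If $p'\ge1$, the norm is
$\lesssim(\vr_1/\vr)^{i+1}\le g^{\delta/100}$.
\item A sink with $p\ge3$ has norm
$\lesssim\sqrt T\,g\,m^{-1/2}\vr_1^{-3}\le g^{\delta/10}$, since the
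output is averaged over.
\item A sink with $p=2$ has $i\ge1$ and a hard output. Its norm is
$\lesssim\sqrt T\,g\vr^{-1}\vr_1^{-2}\le g^{1/4}$.
\item A sink with $p=1$ has $i\ge2$, since $b$ has mean zero. The
outermost $\phi$ is contracted across a $\theta$, which gains a factor
$m$ as in (b). The norm is
$\lesssim\sqrt T\,\vr^{-3}m\vr_1^{-1}\le g^{1/4}$.
\end{itemize}
Thus $Y^\tau\cdot\nabla$ has norm $\lesssim\eta_1:=g^{\delta/100}$.

Now follow $\lambda Y^\tau$ for $0\le\tau\le1$, starting from $z^0$,
and then $Dz+\lambda Y$ for a time $t$. Define $z^{(r)}(t)$ as the
coefficient of $\lambda^r$ in the result, and $z^\app,\psi^\app$ as
before. On an observable, the operators $\mathcal I_r(t)$ act first
and are estimated in $\|\cdot\|_\vr$. The iterated integrals of
$Y^\tau\cdot\nabla$ act afterwards and are estimated in
$\|\cdot\|_{\vr_1}$. For polynomials without constant term,
$\vr_1^{-1}\|F\|_{\vr_1}\le\vr^{-1}\|F\|_\vr$. So \eqref{mom} holds
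with $\eta_1$ in place of $\eta$.

Along the first flow,
\[
\frac{\dif}{\dif\tau}\big(z+\tau g\alpha b(z)\big)
=(1+\tau\cB)\Big(\frac{\dif z}{\dif\tau}-Y^\tau\Big)
+(-\tau\cB)^Ig\alpha b .
\]
The right side is estimated exactly like the residual in Step 1 of
Appendix \ref{a:app}. Hence $\psi^\app(0)-z^0$ and its derivatives
with respect to $z^0$ are smaller, in every $L^q$, than any prescribed
power of $1/n$, once $I$ and $M$ are large. The proof of Lemma
\ref{l:app} therefore applies to datum (G), and we conclude as for
datum (B). \qed

\appendix

\section{Proof of Lemma \ref{l:count}}\label{a:count}

On a cell of the grid, $2\sum\sin b_i$ and $s(b_i)$ vary by $O(1/n)$.
Since $h\le n$, it is enough to prove the estimates for Lebesgue
measure and shells of width $C/h$.

For $p=2$ the energy is $4\sin(q/2)\cos x$, with $x=b_1-q/2$. The set
$\{x:|\cos x-E'|\le\zeta\}$ has measure at most $C\zeta^{1/2}$ for
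every $E'$, and at most $C\zeta/|\sin x_0|$ if $E'=\cos x_0$. These
two bounds give (i). For the second estimate in (i), note that
$E'=\pm\cos(q/2)$.

For $p=3$, the critical points of $2\sum\sin b_i$ on $\{\sum b_i=q\}$
have $\cos b_1=\cos b_2=\cos b_3$. The Hessian determinant there is
$4\sum_{i<j}\sin b_i\sin b_j$, which equals $12\sin^2b_1$ or
$-4\sin^2b_1$. It vanishes only at $(0,0,0)$ and $(\pi,\pi,\pi)$. For
a compact family of functions of two variables with nondegenerate
critical points, the Morse lemma shows that a shell of width $\zeta$
has measure $O(\zeta\log(2+1/\zeta))$. This treats the complement of a
neighbourhood of the two degenerate points.

Near $(0,0,0)$, on the region $\tau\le\max|b_i|\le2\tau$, put
$b=\tau x$. The energy becomes
$2q-\frac13\tau^3(\sum x_i^3+O(\tau^2))$. On the planes
$\sum x_i=\mathrm{const}$, the function $\sum x_i^3$ has only
nondegenerate critical points with $1\le\max|x_i|\le2$. So this region
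contributes $\lesssim\tau^2(h\tau^3)^{-1}$. The other degenerate point
is treated in the same way. Summing over dyadic $\tau$ gives the
second claim of (ii). The first follows by taking $\tau=h^{-1/3}$,
since the remaining triples have measure $O(\tau^2)$.

For $p\ge4$, fix all the modes but three. The sum $q'$ of these three
is uniformly distributed, and one of them has $s\ge s(q')/3$. By (ii),
$\rho_p\lesssim\int\min(1,(hs(q'))^{-1})\,\dif q'\lesssim1/h$. \qed

\section{Proof of Lemma \ref{l:app}}\label{a:app}

Let $A_1$ be a large number, to be fixed in terms of $A$.

\paragraph{Step 1: the residual.}
Differentiation with respect to one component of $z^0$ has norm at
most $C/m\le Cn$ on Wick polynomials of bounded degree. So the
derivatives $\partial z^{(r)}_y$ and $\partial(\theta z^{(r)})_y$
satisfy \eqref{mom} with an extra factor $n$. By \eqref{nf} and
\eqref{Y}, the residual $R=\dot\psi^\app-X(\psi^\app)$ is
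\[
R=(1+\cB)\big(\dot z^\app-Dz^\app-Y(z^\app)\big)-(-\cB)^ID\cN .
\]
We have $\|\cB\|_{\ell^2\to\ell^2}\le C\vr^{-1}\|\phi\|_\infty$. By
\eqref{mom}, the $L^q$ norms of $\|\phi\|_\infty$ grow more slowly
than any power of $n$. So the last term and its derivatives are
$O(n^C\vr^{-I/2})$ in $L^q$, with an absolute exponent $C$. The
bracket in the first term is a sum of products of the $z^{(r)}$ of
total order at least $M$. It is $O(n^{C(I)}\eta^M)$, and so are its
derivatives. Choosing first $I$ and then $M$, we make $R$ and
$\partial R$ smaller in every $L^q$ than any prescribed power of $1/n$.

Let $J(t)=\partial\psi^\app(t)/\partial z^0$. The time derivatives of
$\psi^\app$ and $J$ have moments bounded by powers of $n$. We use
\[
\sup_t|F|^q\le|F(0)|^q+q\int_0^T|F|^{q-1}|\dot F|\,\dif t
\]
with $q$ large, and Markov's inequality. Outside an event of
probability $n^{-A_1}$ we obtain, on $[0,T]$,
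\[
g\|\psi^\app\|_\infty\le\tfrac12,\quad\|J\|\le n^3,\quad
\|J(0)-1\|\le\tfrac12,\quad
\int_0^T(\|R\|+\|\partial R\|)\le n^{-A_1}.
\]

\paragraph{Step 2: stability on the small ring.}
The linearization of \eqref{eq} along $\psi^\app$ is
$\dot U=D\mathsf H(t)U$, $U(0)=1$, with $\mathsf H$ diagonal. Hence
$UDU^{\mathsf T}=D$, and the range of $U-1$ lies in that of $D$. Let
$D^+$ be the pseudoinverse of $D$, so that $\|D^+\|\le n$. Then
\[
U^{-1}=1-DU^{\mathsf T}D^+(U-1),\qquad
\|U^{-1}\|\le Cn(1+\|U\|)^2 .
\]
Differentiating the equation for $\psi^\app$ gives
\[
J(t)=U(t)\Big(J(0)+\int_0^tU^{-1}\partial R\Big).
\]
As long as $\|U\|\le n^4$, the integral has norm less than $1/4$, and
therefore $\|U\|\le4n^3$. By continuity this bound holds on $[0,T]$,
and $\|U^{-1}\|\le Cn^7$.

If $\zeta$ is the difference between a solution of \eqref{eq} and
$\psi^\app$, Duhamel's formula now gives, while $\|\zeta\|\le1$,
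\[
\|\zeta(t)\|\le Cn^{10}\Big(\|\zeta(0)\|+n^{-A_1}+\int_0^t\|\zeta\|^2\Big).
\]
For $A_1\ge30$ we conclude that $\|\zeta(0)\|\le n^{-A_1}$ implies
$\|\zeta(t)\|\le n^{11-A_1}$ on $[0,T]$.

\paragraph{Step 3: the true chain.}
We use a propagation estimate of the kind familiar from infinite
anharmonic crystals \cite{BM}. Extend $\psi$ periodically to $\Z$. Let
\[
\mathsf h_x=\tfrac12\psi_{2x-1}^2+\tfrac{1-g^2\sigma}2\psi_{2x}^2
+\tfrac{g\alpha}3\psi_{2x}^3+\tfrac{g^2\beta}4\psi_{2x}^4+C_1g^{-2}.
\]
For $C_1$ large,
$C\mathsf h_x\ge1+\psi_{2x-1}^2+\psi_{2x}^2+g^2\psi_{2x}^4$.
Conservation of energy and translation invariance give
\begin{equation}\label{en}
\E\mathsf h_x(t)=\E\mathsf h_x(0)\le Cn .
\end{equation}
Let $L$ be the even integer nearest to $n^{2A+10}$, and put
$\Lambda(t)=C\big(\sum_{|x|\le L}\mathsf h_x(t)\big)^{1/2}$. We use
\eqref{en} and the bound of $|\dot\psi_y|$ by the neighbouring
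energies. Outside an event of probability $Cn^{-A}$ they give
\begin{equation}\label{crude}
\int_0^T\Lambda\le n^{A+2}L^{1/2}\le CL/n^3,\qquad
\sup_{t\le T}|\psi_{\pm L}(t)|\le n^{A+2}.
\end{equation}

For each even $y_0$ with $|y_0|\le L$, centre a small ring at $y_0$
and form $\psi^\app$ from the $\xi$'s on it. Let $\psi^{[y_0]}$ be the
exact solution on this ring whose datum is $\psi(0)$ for
$|y-y_0|\le n/4$ and $\psi^\app(0)$ elsewhere. The kernels of $f$ and
$f/\sin$ decay faster than any power. So this datum is within
$n^{-A_1}$ of $\psi^\app(0)$, except with probability $n^{-A_1}$. Take
$A_1=3A+30$. Outside an event of probability $Cn^{-A}$, Step 2 applies
to all these rings, and in particular $g|\psi^{[y_0]}|\le1$.

On the set $g|\psi|\le1$ the equations have a bounded Lipschitz
constant. Suppose that two solutions in this set agree initially
within distance $d_0\ge n/8$ of a site. By Picard iteration they
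differ there by at most $2g^{-1}(CT)^{d_0}/d_0!$, which is less than
$e^{-n}$ if $K_0$ is large. Thus the field defined by
$\bar\psi_y=\psi^{[y_0]}_y$ for $y\in\{y_0-1,y_0\}$ solves \eqref{eq}
for $|y|<L$ up to an error $Ce^{-n}$. It is also within $e^{-n}$ of
$\psi^{[0]}$ for $|y|\le n/10$.

The difference $\zeta=\psi-\bar\psi$ vanishes initially and satisfies
\[
|\dot\zeta_y|\le\Lambda_y(|\zeta_{y+1}|+|\zeta_{y-1}|)+Ce^{-n}.
\]
Here $\Lambda_y\le\Lambda(t)$ always, and $\Lambda_y\le C$ if
$|\zeta_{y\pm1}|\le1$. We claim that $|\zeta_y|<\omega+\omega_y$, where
\[
\omega=e^{C't-n},\qquad
\omega_y=n^{A+3}\exp\Big(|y|-L+C'\int_0^t\Lambda\Big),
\]
$C'$ is a large constant and $K_0\ge2C'$. The claim holds at $t=0$,
and at $y=\pm L$ by \eqref{crude}. Consider a first time and site at
which equality occurs. If $\omega_y\le\omega$, then
$|\zeta_{y\pm1}|\le4\omega\le1$, so $|\dot\zeta_y|\le9C\omega$.
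Otherwise $|\dot\zeta_y|\le8\Lambda\omega_y+C\omega$. In both cases
$|\dot\zeta_y|<\dot\omega+\dot\omega_y$, a contradiction.

By \eqref{crude} it follows that $|\zeta_y|\le e^{-n/3}$ for
$|y|\le n/10$. We have found an event $\mathcal G$, of probability at
least $1-Cn^{-A}$, on which $|\psi_y-\psi^\app_y|\le n^{-A}$ for
$|y|\le n/10$ and $t\le T$. The same holds at the two neighbouring
sites.

\paragraph{Step 4: the exceptional event.}
The law of $\psi^\app$ is invariant under even translations, and
$\psi^\app$ solves \eqref{eq} up to $R$. So its mean local energy is
constant up to $O(n^{-A})$, and initially it equals that of $\psi$ to
the same accuracy. On $\mathcal G$ the two local energies differ by
$O(n^{1-A})$, and $\mathsf h_x(\psi^\app)$ has $L^2$ norm $O(n)$.
Subtracting from \eqref{en}, we get
\[
\E\big[\mathsf h_x(t)\mathbf 1_{\mathcal G^c}\big]\le Cn^{1-A/2}.
\]
Since $C\mathsf h_x$ dominates $\psi_{2x-1}^2+\psi_{2x}^2$, we obtain
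$\E|\psi_y-\psi^\app_y|^2\le Cn^{1-A/2}$. As $A$ is arbitrary, the
lemma follows. \qed

\end{document}
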